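# Positive braids with a full twist are determined by their closures: a classification of Lorenz links and T-links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Birman and Kofman proved that Lorenz links and T-links form the same class of links. We determine exactly when two of these links are isotopic. More generally, we prove that if a positive $n$-braid contains a full twist, then every $n$-braid with the same closure is conjugate to it. This proves Conjecture 1 of Birman and Kofman, with no hypothesis on the second braid.

## 1. Introduction

Links are oriented unless stated otherwise. We write $\Delta^2=(\sigma_1\cdots\sigma_{n-1})^n$ for the full twist in $B_n$, and $e(\beta)$ for the exponent sum of $\beta$.

A *Lorenz vector* is a sequence of integers $d=(d_1,\dots,d_p)$ with $p\ge2$ and $2\le d_1\le\dots\le d_{p-1}=d_p$. Apart from split unknotted components, every Lorenz link comes from such a vector. The main theorem of Birman and Kofman [BK, Theorem 1] identifies the Lorenz link of $d$ with the T-link $T(d)$, the closure of $\prod_{j=1}^p(\sigma_1\cdots\sigma_{d_j-1})$. Many vectors can give the same link, and their theorem does not say which ones do.

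Put $t=t(d)=\#\{j:j+d_j>p\}$ and $\bar d_j=\#\{i:d_i>d_p-j\}$. By [BW] and [BK, §4], $T(d)$ is also the closure of the $t$-braid
$$M(d)=\Delta^2\prod_{j=1}^{p-t}(\sigma_1\sigma_2\cdots\sigma_{d_j-1})\prod_{j=1}^{d_p-t}(\sigma_{t-1}\sigma_{t-2}\cdots\sigma_{t-\bar d_j+1}).$$
Birman and Kofman conjectured that any two $t$-braid representatives of a Lorenz link are conjugate [BK, Conjecture 1].

### Previous results

The correspondence of [BK] has been extended to Lorenz-like templates by de Paiva, Hui and Rodríguez Migueles [dPHR]. On the isotopy problem, de Paiva [dP] found new equivalences between T-link presentations, a parameter-counting obstruction to isotopy, and infinite families with a unique presentation. He also showed that the number of presentations of a link is unbounded even at fixed braid index.

A positive braid with a full twist realizes the braid index of its closure, by Franks and Williams [FW]. Etnyre and Van Horn-Morris [EV] proved that every other minimal braid for that link is quasipositive. To my knowledge, uniqueness up to conjugacy was known in three general settings:

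- torus links (Schubert; see [BK, §4]);
- three strands (Birman and Menasco [BM]);
- sufficiently many full twists, with a threshold depending on the number of strands (Malyutin and Netsvetaev [MN]; see also Ito [I]).

### New results

One full twist suffices, on any number of strands.

**Theorem A.** *Let $n\ge2$ and $\beta=\Delta^2\alpha\in B_n$, where $\alpha$ is a positive, possibly trivial, braid. If $\beta'\in B_n$ is any braid whose closure is isotopic to that of $\beta$, then $\beta'$ is conjugate to $\beta$.*

This turns the Birman–Kofman correspondence into a classification.

**Theorem B.** *For Lorenz vectors $d,d'$, the following are equivalent.*

1. *The T-links $T(d)$ and $T(d')$, equivalently the Lorenz links of $d$ and $d'$, are isotopic.*
2. *$t(d)=t(d')$, and $M(d)$ is conjugate to $M(d')$.*
3. *$t(d)=t(d')$, and the positive words $M(d)$ and $M(d')$ are related by cyclic rotations and the moves $\sigma_i\sigma_{i+1}\sigma_i\leftrightarrow\sigma_{i+1}\sigma_i\sigma_{i+1}$ and $\sigma_i\sigma_j\leftrightarrow\sigma_j\sigma_i$ $(|i-j|>1)$.*

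*The minimal-index braids representing $T(d)$ are exactly the conjugates of $M(d)$. The unoriented links $T(d)$ and $T(d')$ are isotopic if and only if (2) holds for $M(d')$ or for $M(d')$ read backwards.*

The moves in (3) preserve word length, so (3) is a finite test. Theorem A also applies to horseshoe links without split trivial components, since these are closures of positive braids with a full twist [dPL]. It becomes false if $\Delta^2$ is replaced by the half twist $\Delta$ (§6).

### Method

We realize the closure $K$ of $\beta$ as a union of closed Reeb orbits, in such a way that every other closed orbit links $K$ at least $n$ times. The braid $\beta'$ gives a family of holomorphic spheres, each meeting the cone over $K$ in $n$ points. The linking bound forces this family to degenerate to the pages of the open book of $\beta$. The family is then an annulus, with monodromy $\beta'$ at one end and $\beta$ at the other.

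Several ideas come from elsewhere. Controlling a braid through the critical values of a loop of polynomials goes back to Rudolph; see also Bode [Bo]. Holomorphic open books are due to Hofer, Wysocki and Zehnder [HWZ2], and our explicit model is in the spirit of Wendl [W1]. Linking numbers are used to restrict limits of holomorphic curves in [HMS].

## 2. Quoted results

We draw $\sigma_i$ as a counterclockwise half twist. The mirror convention of [BK] does not affect the theorems. Let $\lambda_0$ be the standard radial Liouville form on $\mathbb C^2$, and give $S^3$ the contact structure $\ker\lambda_0$.

**(Q1)** [FW] The closure of $\beta=\Delta^2\alpha$ has braid index $n$. Moreover, the extreme degrees $d_\pm$ of its HOMFLY polynomial attain the Morton–Franks–Williams bounds $e-n+1\le d_-$ and $d_+\le e+n-1$. Applying these bounds to $\beta'$ gives $e(\beta')=e(\beta)$.

**(Q2)** A transverse closed $m$-braid with exponent sum $e$ has self-linking number $e-m$ (Bennequin). The closure of a positive $n$-braid $\beta$ has exactly one transverse representative with self-linking number $e(\beta)-n$, up to transverse isotopy [EV, §1].

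The remaining facts concern holomorphic curves in dimension four. Let $\lambda$ be a nondegenerate contact form on a closed 3-manifold $Y$, with Reeb field $R$ and kernel $\xi$. Give $\mathbb R\times Y$ the symplectic form $d(e^a\lambda)$. An almost complex structure $J$ on it is *cylindrical* if it is $\mathbb R$-invariant, sends $\partial_a$ to $R$, and restricts to a $d\lambda$-compatible structure on $\xi$. All punctured curves have finite energy.

**(Q3)** [Mc, HLS, W2] A connected holomorphic curve not contained in a properly embedded holomorphic surface meets it in isolated points of positive index. The index is $1$ exactly at transverse points. A simple holomorphic sphere with $c_1=2$ and self-intersection $0$ is embedded, and has a neighbourhood smoothly fibred by homologous holomorphic spheres.

**(Q4)** [HWZ1, S] Suppose an end of a curve is asymptotic to a Reeb orbit $\gamma$ and is not contained in $\mathbb R\times\gamma$. In suitable cylindrical coordinates $(\rho,\tau)$, its displacement from $\mathbb R\times\gamma$ is
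$$e^{\mu\rho}(\nu(\tau)+o(1)),\qquad \nabla_\tau\nu=\mu J\nu .$$
Here $\nu$ is a nowhere zero section of $\gamma^*\xi$, and $\nabla$ is the connection defined by the linearized Reeb flow. At a positive end $\mu<0$, and at a negative end $\mu>0$.

**(Q5)** [W3] Let $W$ be a symplectic 4-manifold with a negative cylindrical end, and let $U\subset W$ be relatively compact and open. After a generic compatible perturbation of $J$ in $U$, every simple curve meeting $U$ has nonnegative index. A plane $u$ with a negative end at $\gamma$ has index $-1+2c_1(u)-\operatorname{CZ}(\gamma)$. The relative Chern number and the Conley–Zehnder index are computed in the same trivialization of $\gamma^*\xi$.

**(Q6)** [BEHWZ] In such a $W$, compact away from its end, a sequence of holomorphic spheres of bounded area has a subsequence converging to a stable connected holomorphic building of genus zero, in the same homology class. The building has a main level in $W$ and possibly lower levels in $\mathbb R\times Y$. Convergence is smooth on compact sets away from nodes and punctures, after translation in the case of a lower level.

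Until §6, $\beta$ and $\beta'$ are as in Theorem A, and $S^1=\mathbb R/2\pi\mathbb Z$.

## 3. A Reeb flow adapted to $\beta$

**Lemma 1.** *There is a smooth loop $P_\theta$, $\theta\in S^1$, of monic polynomials of degree $n$ with simple roots tracing $\beta$, with the following properties. The critical points are simple and form loops $c_1,\dots,c_{n-1}:S^1\to\mathbb C$. Writing $v_j(\theta)=P_\theta(c_j(\theta))$, each $j$ satisfies one of:*

- *(a) $(\arg v_j)'>n$ everywhere;*
- *(b) $(\arg v_j)'\equiv n$, and $b_j(\theta)=P_\theta''(c_j(\theta))/2v_j(\theta)$ has winding number $-2$.*

*Proof.* Consider monic polynomials $Q$ of degree $n$ with root sum zero and with simple, ordered critical points. The critical values are local holomorphic coordinates on this space. Indeed, a tangent vector is a polynomial $\dot Q$ of degree at most $n-2$, and the induced variation of the critical values is $(\dot Q(c_j))_j$. This is an isomorphism by Lagrange interpolation.

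Take a base polynomial with simple real roots, and order its roots and critical points increasingly. We represent $\sigma_i$ by the following loop. Move the roots along the real line until the polynomial is close to one whose $i$th and $(i+1)$st roots coincide, all other roots being simple. That limiting polynomial still has simple critical points. In the coordinates above, move the small $i$th critical value once counterclockwise around a circle centred at $0$, fixing the others. The two nearby roots make a positive half twist. Then return along the real path.

Concatenating these loops gives a smooth loop representing $\alpha$. Along it the argument of the $j$th critical value is nondecreasing, with total increase $2\pi k_j$, where $k_j$ counts the letters $\sigma_j$ in $\alpha$. Replace each lifted argument $g_j(\theta)$ by
$$(1-\epsilon)g_j(\theta)+\epsilon(g_j(0)+k_j\theta).$$
For small $\epsilon>0$ this change lifts to a nearby loop $Q_\theta$, which still represents $\alpha$. The $j$th argument now has positive derivative if $k_j>0$, and is constant if $k_j=0$.

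If a polynomial $Q$ has real roots $p_k$, then at a critical point $c$ that is not a root,
$$Q''(c)/Q(c)=-\sum_k(c-p_k)^{-2}<0.$$
Take the circles and $\epsilon$ small. Then, when $k_j=0$, this ratio at the $j$th critical point of $Q_\theta$ always has negative real part, so its winding number is zero.

Finally put $P_\theta(z)=e^{in\theta}Q_\theta(e^{-i\theta}z)$. This adds a full twist to the braid, multiplies the critical values by $e^{in\theta}$, and multiplies the ratio above by $e^{-2i\theta}$. ∎

Regard $P$ as a function on $S^1\times\mathbb C$; primes on $P$ denote $z$-derivatives. Put
$$K=P^{-1}(0),\qquad \eta=d\arg P-n\,d\theta,\qquad s=|z|^2/2,\qquad \phi=\arg z.$$
Let $h$ be the union of the curves $h_j=\{(\theta,c_j(\theta))\}$ of type (b). Let $\ell=\min(1,\operatorname{dist}(\cdot,h))$, with $\ell\equiv1$ if $h$ is empty. For a real function $H(\theta,z)$, put $X_H=-i\nabla_zH$. Thus $X_{-s}=\partial_\phi$.

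**Lemma 2.** *There is a smooth function $H$ on $S^1\times\mathbb C$ such that, with $V=\partial_\theta+X_H$:*

1. *$H=\mathrm{const}-\Omega s$ for large $s$, where $\Omega>1$ is irrational;*
2. *$V$ is tangent to $K$ and to $h$;*
3. *$\eta(V)\ge\delta\ell^2$ off $K$, for some $\delta>0$;*
4. *all closed orbits of $V$, including multiple covers, are nondegenerate.*

*Proof.* Choose a compactly supported $H_0$ such that $V_0=\partial_\theta+X_{H_0}$ is tangent to $K\cup h$. This only prescribes $\nabla_zH_0$ along disjoint curves. The function $\eta(V_0)$ has three properties.

- It is bounded. Near $K$, tangency gives $dP(V_0)=O(|P|)$, and at infinity $\partial_\theta P/P\to0$.
- On a critical curve of type (a), it equals $(\arg v_j)'-n>0$.
- Near $h_j$ it is $O(\ell^2)$.

To see the last property, put $\zeta=z-c_j(\theta)$. Near $h_j$ we have $\eta=d\psi$, where
$$\psi=\arg(P/v_j)=\operatorname{Im}(b_j\zeta^2)+O(|\zeta|^3).\tag{3.1}$$
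Since $V_0$ is tangent to $h_j$, it follows that $V_0\psi=O(|\zeta|^2)$.

Choose $s_1$ so that all roots, and hence all critical points, lie in $\{s<s_1\}$. Choose smooth nondecreasing functions $g_1,g_2$ as follows. The function $g_1$ is the identity up to the maximum of $|P|^2$ on $\{s\le s_1+1\}$, and is eventually constant. The function $g_2$ vanishes for $s\le s_1$ and has slope $1$ for $s\ge s_1+1$. For $G=-g_1(|P|^2)-g_2(s)$,
$$\eta(X_G)=-\langle\nabla_zG,\nabla_z\log|P|\rangle=2g_1'(|P|^2)|P'|^2+g_2'(s)\operatorname{Re}\frac{zP'}{P}.$$
If $|p|<|z|$, then $\operatorname{Re}\frac{z}{z-p}>\frac12$. Hence $\eta(X_G)\ge2|P'|^2$ for $s\le s_1+1$, and $\eta(X_G)\ge n/2$ elsewhere.

So $\eta(X_G)$ is nonnegative, and is bounded below by a positive constant outside any neighbourhood of the critical curves. Near $h$ it is bounded below by a positive multiple of $\ell^2$, because the critical points are simple. Therefore $H=H_0+\Omega G$ satisfies (1)–(3) for large irrational $\Omega$.

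Choose $s_2>s_1$ so that (1) holds for $s\ge s_2$. That region is invariant and contains no closed orbit. Consider perturbations $k$ of $H$, supported in $\{s\le s_2\}$, with $\nabla_zk=0$ along $K\cup h$. They satisfy
$$|\eta(X_k)|\le|\nabla_zk|\,|P'/P|\le C\|k\|_{C^2}\,\ell^2,$$
so small ones preserve (1)–(3). Their $z$-Hessians along $K\cup h$ are arbitrary, and they are unrestricted near every other closed orbit. The usual generic nondegeneracy theorem for periodic Hamiltonians [R] therefore gives (4). ∎

By adding a constant to $H$, write $H=\Omega(s_0-s)+H_1$. Here $H_1$ is a fixed compactly supported function and $s_0$ is as large as we wish. Since $\Omega>1$, we can choose $s_0>s_2$ so that
$$H>0\quad\text{and}\quad H-s\,\partial_sH>s_0\qquad\text{on }\{s<s_0\}.\tag{3.2}$$
In $\mathbb C^2$, with coordinates $(w,z)$ and $\theta=\arg w$, define
$$A=\{w=0,\ s=s_0\},\qquad Y=\{|w|^2/2=H(\theta,z),\ s<s_0\}\cup A.$$
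Near $A$, the hypersurface $Y$ is an ellipsoid. By (3.2) it is transverse to the radial field. Thus $\lambda=\lambda_0|_Y$ is a contact form, and radial projection $Y\to S^3$ is a contactomorphism preserving $\theta$.

On $Y\setminus A=S^1\times\{s<s_0\}$ we have
$$\lambda=H\,d\theta+s\,d\phi,\qquad R=\frac{V}{H-s\,\partial_sH}.$$
Near $A$ this reads $R=(\partial_\theta+\Omega\partial_\phi)/\Omega s_0$. So $A$ is a Reeb orbit of period $2\pi s_0$, and its linearized flow rotates $w$ uniformly through $2\pi/\Omega$ in one period. In particular $\lambda$ is nondegenerate. By (3.2),
$$\text{every closed orbit other than the simply covered }A\text{ has period greater than }2\pi s_0.\tag{3.3}$$

The link $K\subset Y$ is a union of Reeb orbits. It is a transverse closed braid with axis $A$, representing $\beta$. For a loop $c$ in $Y\setminus(A\cup K)$,
$$\operatorname{lk}(c,K)=\frac1{2\pi}\int_c d\arg P,\tag{3.4}$$
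since both sides equal $1$ on the meridians of $K$ and $0$ on the meridian of $A$.

**Lemma 3.** *In a global trivialization of $\xi=\ker\lambda$, each $h_j$ has $\operatorname{CZ}(h_j)=4$.*

*Proof.* Take quadratic terms in Lemma 2(3), using (3.1). They show that $\operatorname{Im}(b_j\zeta^2)$ strictly increases along nonzero solutions of the linearized flow. Hence each of the two sectors $\{\operatorname{Im}(b_j\zeta^2)>0\}$ is forward invariant. These sectors make one positive turn along $h_j$, because $b_j$ has winding number $-2$.

The nondegenerate return map therefore has a positive real eigenvalue, and the corresponding solution makes one positive turn. So $\operatorname{CZ}=2$ in the trivialization given by $z$.

The orbit $h_j$ is a closed 1-braid. Its $z$-framing is the Seifert framing, and its self-linking number is $-1$ by (Q2). Passing to a global trivialization therefore adds $2$. ∎

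## 4. Holomorphic curves in $\mathbb R\times Y$

Choose a smooth function $\kappa>0$ on $(0,s_0)$ with
$$\kappa=\frac1{2s}\ \text{ near }0,\qquad \kappa=\frac{\Omega s_0}{2s(s_0-s)}\ \text{ near }s_0.$$
The vectors $\partial_s$ and $\partial_\phi-sR$ span $\xi$ for $0<s<s_0$. Define a cylindrical structure $J_Y$ by
$$J_Y\partial_s=\kappa(s)(\partial_\phi-sR).$$
Near $z=0$, this is the standard structure of the $z$-plane, carried to $\xi$ by projection along $R$. Near $A$ we have
$$dw(\partial_s)=-\frac{w}{2(s_0-s)},\qquad dw(\partial_\phi-sR)=-\frac{isw}{\Omega s_0},$$
so there $J_Y|_\xi$ is the pullback of $i$ by $dw$. Thus $J_Y$ is smooth everywhere.

Let $f$ satisfy $f'=s\kappa$. Then $f$ is smooth at $0$ and tends to $+\infty$ at $s_0$. Since $J_Y(\partial_s+f'\partial_a)=\kappa\partial_\phi$, the properly embedded planes
$$L_{c,\theta}=\{(c+f(s),\theta,z):s<s_0\},\qquad(c,\theta)\in\mathbb R\times S^1,$$
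are holomorphic. They are the fibres of the submersion $q=(a-f(s),\theta)$ on $\mathbb R\times(Y\setminus A)$. We call them *pages*.

**Lemma 4.** *A holomorphic plane $v:\mathbb C\to\mathbb R\times Y$ with positive end at the simply covered orbit $A$ is a diffeomorphism onto a page.*

*Proof.* The plane is not contained in $\mathbb R\times A$, since $A$ is not contractible there. In the coordinate $w$, the section $\nu$ of (Q4) has the form $Ce^{ik\phi}$, and $\mu$ is a positive multiple of $k-1/\Omega$. As $\mu<0$, we get $k\le0$. But $k$ is the winding number of $w\circ v$ at infinity, which is the intersection number of $v$ with $\mathbb R\times A$. By (Q3), $k=0$ and $v$ misses $\mathbb R\times A$.

Hence $\theta\circ v$ lifts to a real function on $\mathbb C$ with a finite limit at infinity. Such a function attains a maximum or a minimum. If $v$ were not contained in a page, then by (Q3) the map $q\circ v$ would have positive local degree at every point. It would be open, which is a contradiction.

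So $v$ is a proper holomorphic map to a page. Its degree is one because its end covers $A$ once. ∎

**Lemma 5.** *Consider a negative end of a holomorphic curve, asymptotic to $\gamma$ and not contained in $\mathbb R\times K$. Let $c$ be the projection to $Y$ of a circle far out on this end, oriented like $\gamma$. Then $c$ misses $K$, and $\operatorname{lk}(c,K)\ge n$. Equality implies that $\gamma$ is $A$ or some $h_j$, simply covered.*

*Proof.* Suppose $\gamma\not\subset K$, so that $\operatorname{lk}(c,K)=\operatorname{lk}(\gamma,K)$. For the $m$-fold cover of $A$ this number is $mn$. Any other $\gamma$ has $\theta$-degree $m\ge1$, and (3.4) gives
$$\operatorname{lk}(\gamma,K)=mn+\frac1{2\pi}\int_\gamma\eta.$$
By Lemma 2(3), the integral is nonnegative, and is positive unless $\gamma\subset h$.

Now suppose $\gamma\subset K$, with $\theta$-degree $m\ge1$. By (Q4), $c$ misses $K$, and $\operatorname{lk}(c,K)$ is the winding number of $dP(\nu)$. Passing to the limit at $K$ in Lemma 2(3) gives
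$$\frac{d}{d\theta}\arg dP(\zeta)>n$$
for every nonzero solution $\zeta$ of the linearized flow. The derivative of $\nu$ differs from that of such a solution by $\mu J\nu$, with $\mu>0$. Since $dP:\xi\to\mathbb C$ preserves orientation along $K$, this term contributes positively to the derivative of the argument. Hence $\operatorname{lk}(c,K)>mn$. ∎

## 5. Proof of Theorem A

### Step 1. A manifold containing both braids

Represent $\beta'$ by a smooth loop of configurations $\{y_1(\tau),\dots,y_n(\tau)\}\subset\mathbb C$, $\tau\in S^1$. Add $Ne^{i\tau}$ to every point, with $N$ large. This preserves the conjugacy class and ensures that
$$\operatorname{Im}(\bar y_jy_j')>0.\tag{5.1}$$
In a second copy of $\mathbb C^2$, with coordinates $(x,y)$, consider the cone
$$\mathcal C=\{(re^{i\tau},ry_j(\tau)):r>0,\ \tau\in S^1,\ 1\le j\le n\}.$$
By (5.1), $K'=\mathcal C\cap S^3$ is a transverse closed braid representing $\beta'$.

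By (Q1), (Q2) and contact isotopy extension, there is a diffeomorphism $\Phi:Y\to S^3$ with $\Phi(K)=K'$ and $\Phi^*\lambda_0=g\lambda$ for some $g>0$. The map
$$(a,p)\mapsto(e^a/g(p))^{1/2}\,\Phi(p)$$
identifies $(\mathbb R\times Y,e^a\lambda)$ with $(\mathbb C^2\setminus0,\lambda_0)$, and $\mathbb R\times K$ with $\mathcal C$. We use this identification from now on. The letters $\theta,z$ continue to denote coordinates on $Y$.

Put
$$X=\{|x|<3\}\times\mathbb{CP}^1,\quad W=X\setminus\{(0,0)\},\quad \Sigma=\mathcal C\cap W,\quad S=\{y=\infty\}.$$
Each component of $\Sigma$ is a properly embedded open annulus. Give $X$ a product symplectic form $\omega$ that is standard on a region $\{|y|\le N'\}$ containing $\Sigma$ and the unit ball. Choose $a_0$ so that $(-\infty,a_0+1]\times Y$ lies in the ball of radius $1/2$.

There is an $\omega$-compatible $J$ on $W$ such that:

- $J=J_Y$ on $(-\infty,a_0]\times Y$;
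- $\Sigma$, $S$, and the spheres $\{x\}\times\mathbb{CP}^1$ with $|x|\ge1$ are holomorphic.

Indeed, each tangent plane of $\Sigma$ is the graph of a real linear map $B:\mathbb C_x\to\mathbb C_y$, and $\det B>0$ by (5.1). On $\{|x|\ge1\}$ take $J=i\oplus j$. Here $j$ is a positively oriented complex structure on the vertical tangent planes, equal to $BiB^{-1}$ along $\Sigma$ and to $i$ near $S$. Take the product structure near all of $S$. Note that $J_Y$ preserves $T\Sigma$, since $K$ consists of Reeb orbits. Extend $J$ first along the symplectic surface $\Sigma$, preserving $T\Sigma$, and then over $W$. At both stages the pointwise spaces of choices are contractible.

Finally perturb $J$ as in (Q5), in the set $U=(a_0,a_0+1)\times(Y\setminus K)$. This preserves both listed properties. We apply (Q5) and (Q6) only to curves in $\{|x|\le1\}$, so for that purpose we may regard $X$ as an open subset of $\mathbb{CP}^1\times\mathbb{CP}^1$.

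### Step 2. The family of spheres

Let $\mathcal M$ be the set of unparametrized holomorphic spheres in $W$ in the fibre class $[\{x\}\times\mathbb{CP}^1]$. For $F\in\mathcal M$,
$$F\cdot F=0,\qquad c_1(F)=2,\qquad F\cdot S=1,\qquad F\cdot\Sigma=n.$$
The third equality shows that $F$ is simple. By (Q3), these spheres are embedded, are pairwise disjoint, and fibre an open set $\mathcal W\subset W$. Write $\pi:\mathcal W\to\mathcal M$ for this sphere bundle.

Intersection with $S$ identifies $\mathcal M$ with an open subset of the disc $S$ containing $\{1\le|x|<3\}$. By disjointness, all the remaining spheres lie in $\{|x|<1\}$.

**Lemma 6.** *Every sequence in $\mathcal M$ of spheres in $\{|x|\le1\}$ has a subsequence converging either to a sphere in $\mathcal M$ or to a two-level building $(u,v)$. In the second case, $u$ is a plane in $W$ disjoint from $\Sigma$, and $v$ parametrizes a page.*

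*Proof.* Take a limit building by (Q6). Each nonconstant component of its main level becomes a cycle in $X$ when the origin is added. This cycle has positive $\omega$-area, so it is a positive multiple of the fibre class, which generates $H_2(X)$. These cycles sum to the fibre class. Hence there is exactly one such component $u$. It satisfies $u\cdot S=1$, so it is simple and is not contained in $\Sigma$.

A level with only one nonconstant component has no constant components. Otherwise, stability and genus zero would force a maximal connected union of constant components to be attached to at least three distinct nonconstant components of that level. So if $u$ has no punctures, we are in the first case.

Suppose $u$ has $k\ge1$ punctures, necessarily negative. Cut $u$ and $\Sigma$ at a very low level $\{a\}\times Y$, obtaining loops $c_1,\dots,c_k$ and the link $K$. Cap both off inside the ball of $X$ bounded by this level. Intersection numbers in the ball are linking numbers in its boundary, so
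$$n=u\cdot\Sigma+\sum_{i=1}^k\operatorname{lk}(c_i,K).$$
By (Q3) and Lemma 5, we conclude that $k=1$, that $u$ misses $\Sigma$, and that its asymptotic orbit $\gamma$ is $A$ or some $h_j$, simply covered.

A global trivialization of $\xi$ gives a trivialization of $\det_{\mathbb C}TW$ on the boundary of the ball, and this extends over the ball. Hence $c_1(u)=2$ in that trivialization, and $u$ has index $3-\operatorname{CZ}(\gamma)$. The curve $u$ meets $U$, since it runs from $S$ to the negative end and misses $\Sigma$. By (Q5), $\operatorname{CZ}(\gamma)\le3$. Lemma 3 now gives $\gamma=A$.

Every nonconstant curve in $\mathbb R\times Y$ has a positive puncture. So the next level has exactly one nonconstant component $v$, whose only positive end is $A$. By Stokes' theorem, the periods of its negative ends sum to at most $2\pi s_0$. By (3.3), $v$ is either a plane or a cylinder from $A$ to $A$ of zero $d\lambda$-energy. The latter is a trivial cylinder, which stability excludes. So $v$ is a plane, there are no further levels, and Lemma 4 applies. ∎

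### Step 3. The family is an annulus, transverse to $\Sigma$

First, $\Sigma\subset\mathcal W$. The set $\Sigma\cap\mathcal W$ is open in $\Sigma$ and contains $\Sigma\cap\{|x|\ge1\}$, so it meets every component of $\Sigma$. It is also closed. To see this, let points of $\Sigma\cap\mathcal W$ converge to $p\in\Sigma$ with $|x(p)|<1$. The main level of a limit of the spheres through these points contains $p$. By Lemma 6, that limit is a sphere in $\mathcal M$.

The map $\pi|_\Sigma:\Sigma\to\mathcal M$ is proper, because $\pi$ is proper and $\Sigma$ is closed in $W$. Its fibres are finite, and its local degrees are the positive intersection indices of (Q3). It is therefore open and discrete. By Stoïlow's theorem it is a branched covering, of degree $n$.

Every sphere meets $\Sigma$, and the image of each component of $\Sigma$ contains $\{1\le|x|<3\}$. Thus $\mathcal M$ is connected. Also $\mathcal M\ne S$, since otherwise properness would make $\Sigma\cap\{|x|\le2\}$ compact. So the planar surface $\mathcal M$ has at least two ends. It has at most two, since an annulus maps properly onto it.

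Hence $\mathcal M$ is an annulus. By the Riemann–Hurwitz formula, applied to each component of $\Sigma$, there are no branch points. Thus **every $F\in\mathcal M$ meets $\Sigma$ transversely in exactly $n$ points.**

We now have a bundle of oriented spheres over $\mathcal M$, with $n$ unordered marked points $F\cap\Sigma$ and one distinguished point $F\cap S$. The mapping class group of such a fibre is $B_n/\langle\Delta^2\rangle$. The monodromy around the outer loop $x=2e^{i\tau}$ is the conjugacy class of $\beta'$ in this group.

### Step 4. The monodromy at the inner end

Choose a closed disc $E\subset\{s<s_0\}$, centred at $z=0$, with $K\subset S^1\times\operatorname{int}E$. Since the roots of each $P_\theta$ are simple, there is an $\epsilon>0$ with the following property. For every smooth $\vartheta:E\to S^1$ with $|d\vartheta|<\epsilon$, the equation
$$P_{\vartheta(z)}(z)=0\tag{5.2}$$
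has exactly $n$ solutions in $E$, all interior and nondegenerate.

We claim that every $F$ sufficiently near the inner end of $\mathcal M$ contains a graph
$$D_F=\{(a_F(z),\vartheta_F(z),z):z\in E\},\qquad a_F<a_0,\quad|d\vartheta_F|<\epsilon,$$
on which $z$ is an orientation-preserving coordinate. If not, take a sequence of counterexamples tending to that end. It has no limit in $\mathcal M$. By Lemma 6, after passing to a subsequence and translating, pieces of these spheres converge smoothly on compact sets to a page. A page is a graph over $\{s<s_0\}$ with constant $\theta$, so late terms of the sequence contain graphs of the required kind. This proves the claim.

By the choice of $\epsilon$, the disc $D_F$ contains all $n$ points of $F\cap\Sigma$. It is the unique component of $F\cap((-\infty,a_0)\times S^1\times E)$ containing them. Along $\partial D_F$, the sphere $F$ is transverse to the boundary of this region. Hence $D_F$ depends smoothly on $F$.

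Choose a loop $F_\tau$ near the inner end, freely homotopic in $\mathcal M$ to the outer loop, and write $\vartheta_\tau=\vartheta_{F_\tau}$. The discs $D_{F_\tau}$ miss $S$, contain all $n$ marked points, and are trivialized by $z$. So the monodromy of this loop is represented by the braid traced by the solutions of (5.2) with $\vartheta=\vartheta_\tau$.

Deform $\vartheta_\tau(z)$ through $\vartheta_\tau(rz)$, with $r$ decreasing from $1$ to $0$. The bound on $|d\vartheta|$ persists, so this is an isotopy of closed braids. It ends at the braid of roots of $P_{\vartheta_\tau(0)}$. That braid is conjugate to $\beta^m$, where $m$ is the degree of $\tau\mapsto\vartheta_\tau(0)$.

To find $m$, follow the 1-cycle traced by $F_\tau\cap\Sigma$ under the projection $\Sigma\subset\mathbb R\times K\to K$. The deformation just described shows that its class is $m[K]$. The homotopy to the outer loop, lifted through the covering $\pi|_\Sigma$, shows that its class is $[K]$. Hence $m=1$.

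The two loops have conjugate monodromies, so $\beta$ and $\beta'$ are conjugate in $B_n/\langle\Delta^2\rangle$. Thus $\beta'$ is conjugate in $B_n$ to $\beta\Delta^{2k}$ for some integer $k$. By (Q1), $e(\beta')=e(\beta)$, so $k=0$. This proves Theorem A. ∎

## 6. The classification, and sharpness

**Proof of Theorem B.** The braid $M(d)$ is positive with a full twist, and $t(d)\ge2$. By (Q1), $t(d)$ is the braid index of $T(d)$. Theorem A now gives (1)⇒(2) and the description of all minimal braids. The implication (3)⇒(1) is immediate.

For (2)⇒(3) we use an observation of Orevkov (see [F]). By [EM], two conjugate braids of the form $\Delta^2\cdot(\text{positive})$ are joined by a chain of braids of that form, in which consecutive terms are $b$ and $a^{-1}ba$ for a positive left divisor $a$ of $\Delta$. Write $b=ac$ with $c$ positive. Then $a^{-1}ba=ca$ is a cyclic rotation of $ac$. By Garside's theorem, positive words representing the same braid are related by the two relations in (3).

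Finally, any two components of the closure of a positive braid with a full twist have positive linking number. An unoriented isotopy between two such links must therefore preserve all orientations or reverse all of them. Reversing all orientations corresponds to reading the braid word backwards. The last assertion follows from Theorem A. ∎

**A half twist does not suffice.** The closures of $\sigma_1^3\sigma_2^3\sigma_1^5\sigma_2$ and $\sigma_1^3\sigma_2\sigma_1^5\sigma_2^3$ are isotopic by a flype [BM]. These braids are conjugate, respectively, to
$$\Delta\sigma_1^2\sigma_2^3\sigma_1^4\qquad\text{and}\qquad\Delta\sigma_1^4\sigma_2^3\sigma_1^2.$$
The group $B_3/\langle\Delta^2\rangle$ is the free product $\mathbb Z/2*\mathbb Z/3$, generated by $\Delta$ and $\sigma_1\sigma_2$. In the cyclically reduced words of the two braids, the exponents of $\sigma_1\sigma_2$ are
$$(1,1,-1,1,-1,-1)\qquad\text{and}\qquad(1,1,-1,-1,1,-1).$$
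These differ as cyclic sequences, so the braids are not conjugate.
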